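\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}

\numberwithin{equation}{section}

\newtheorem*{main}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dpr}{^{\prime\prime}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
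\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fA}{\mathfrak{A}}

\begin{document}

\title[The isomorphism problem for $q$-deformed Araki--Woods algebras]{The isomorphism problem for $q$-deformed Araki--Woods algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q\in(-1,1)$ be nonzero and let $(H_\R,U_t)$ be a strongly continuous orthogonal representation of $\R$ on an infinite dimensional separable real Hilbert space. We prove that every isomorphism from $\Gamma_q(H_\R,U_t)\dpr$ onto another deformed Araki--Woods algebra is the composition of a Bogoliubov isomorphism and an inner automorphism. These factors are therefore completely classified by $q$ and the equivalence class of $(H_\R,U_t)$, and their outer automorphism group is the orthogonal commutant of the representation. We also show that for $q\neq0$ the $q$-Gaussian factor with infinitely many generators has trivial fundamental group.
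\end{abstract}

\maketitle

\section{Introduction}

Let $q\in(-1,1)$ and let $(H_\R,U_t)$ be a strongly continuous orthogonal representation of $\R$. To these data Hiai \cite{Hi02} attached the \emph{$q$-deformed Araki--Woods algebra} $\Gamma_q(H_\R,U_t)\dpr$. An \emph{equivalence} $O\colon(H_\R,U_t)\to(K_\R,V_t)$ is a surjective real linear isometry such that $OU_t=V_tO$ for all $t$. It induces the \emph{Bogoliubov isomorphism}
$$\Gamma(O)\colon \Gamma_q(H_\R,U_t)\dpr\to\Gamma_q(K_\R,V_t)\dpr;\quad W(f)\mapsto W(Of).$$
The isomorphism problem asks how much of $q$ and $(H_\R,U_t)$ the von Neumann algebra remembers. It can forget a great deal. For $q=0$ and nontrivial almost periodic representations, only the group generated by the eigenvalues survives \cite{Sh97}. If $H_\R$ is finite dimensional and $|q|$ is small, then $q$ is lost as well \cite{GS14,Ne15}.

Houdayer and Isono \cite{HI20} proved that if the weakly mixing part of $(H_\R,U_t)$ is nonzero, then $\Gamma_q(H_\R,U_t)\dpr$ is a full factor of type $\rm III_1$ with trivial bicentralizer. Factoriality and fullness are now known whenever $\dim H_\R\geq2$ \cite{KSW23,KW24}, and the bicentralizer problem has been solved for all type $\rm III_1$ factors \cite{HM26} (see also \cite{Zh26}). For $q\neq0$ and $\dim H_\R=\infty$, the following is known about the isomorphism class:
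\begin{itemize}
\item If $U$ is trivial, the algebra is not a free group factor \cite{Ca23}, and Ding and Yang \cite{DY26} proved that different values of $q$ give non-isomorphic algebras;
\item If $U$ has a nonzero weakly mixing part, or an infinite dimensional almost periodic part with bounded spectrum, Ding and Tan \cite{DT25} proved that the algebra is not a free Araki--Woods factor;
\item Isono \cite{Is26} computed Connes' $\tau$-invariant, constructed a continuum of non-isomorphic examples with the same $\tau$-invariant by the method of \cite{HSV19}, and proved that nontrivial Bogoliubov automorphisms are outer.
\end{itemize}

In this paper, we determine all isomorphisms between these factors. The only assumption on the representation is that it is infinite dimensional, so for $q\neq0$ every factor in the main theorem of \cite{HI20} is covered. Nothing is assumed about the target algebra.

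\begin{main}
Let $q\in(-1,1)\setminus\{0\}$ and let $(H_\R,U_t)$ be a strongly continuous orthogonal representation with $\dim H_\R=\infty$. Let $p\in(-1,1)$ and let $(K_\R,V_t)$ be any strongly continuous orthogonal representation. Put $M:=\Gamma_q(H_\R,U_t)\dpr$ and $N:=\Gamma_p(K_\R,V_t)\dpr$. Suppose that $e\in N$ is a projection and that $\theta\colon M\to eNe$ is a $\ast$-isomorphism.

Then $p=q$, and there are an equivalence $O\colon(H_\R,U_t)\to(K_\R,V_t)$ and an element $u\in N$ with $u^*u=1$ and $uu^*=e$ such that
$$\theta=\Ad(u)\circ\Gamma(O).$$
\end{main}

\begin{maincor}
Let $M$ and $N$ be as in Main Theorem.
\begin{enumerate}
\item[$\rm(1)$] $M\simeq N$ if and only if $p=q$ and the two representations are equivalent.
\item[$\rm(2)$] The map $O\mapsto\Gamma(O)$ induces an isomorphism of Polish groups from $\{O\in\mathcal O(H_\R)\mid OU_t=U_tO\text{ for all }t\}$ onto $\Out(M)$.
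\item[$\rm(3)$] If $U$ is trivial, then the $\rm II_1$ factor $M$ has trivial fundamental group.
\end{enumerate}
\end{maincor}

Thus $M$ remembers both the spectral measure class of $U$ and its multiplicity function. It is never isomorphic to a free Araki--Woods factor, nor to an algebra coming from a finite dimensional representation, even if $U$ has unbounded spectrum. Item (3) contrasts with the case $q=0$, where the fundamental group is $\R_+^*$ \cite{Ra92}. By the results quoted in the first paragraph, neither $q\neq0$ nor $\dim H_\R=\infty$ can be dropped from Main Theorem.

Let $Q$ be the operator on the Fock space which equals $q^n$ on tensors of length $n$. We study the $M$-$M$-bimodules $\cE_k$ of the completely positive maps implemented by $Q^k$. We show that an isomorphism sends some $\cE_k$ to a bimodule of the same kind, and the fusion rules then force it to do so for all multiples of $k$. Our key observation is that this determines the cyclic vector of $\cE_k$ up to unitary conjugacy and a scalar. Hence $Q$, and with it the one-particle space, is intrinsic up to an inner automorphism.

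Two ingredients come from earlier work. In the tracial case, Ding and Yang \cite{DY26} realize $Q$ as a norm limit of averages of left and right field operators (compare \cite{BKS97,Sn03,BCKW23}), and they use it to analyze the ideals generated by the length projections. Lemma \ref{key1} is a quadratic version of their averaging which needs no bound on the spectrum. We also use the Akemann--Ostrand property at infinite length from \cite[Theorem A]{Is26}, of which we include a short proof. In the last section we observe that Lemma \ref{key1} recovers the fullness and bicentralizer statements of \cite{HI20}.

{\hypersetup{linkcolor=black}\tableofcontents}

\section{Preliminaries}

Orthogonal representations act on separable spaces. Inner products are linear in the second variable, and $\odot$ is the algebraic tensor product. We fix a free ultrafilter $\omega$ on $\N$.

\subsection*{$q$-deformed Araki--Woods algebras}

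The $q$-Fock space \cite{BS91} of a Hilbert space $H$ is $\cF_q(H)=\C\Omega\oplus\bigoplus_{n\geq1}H^{\otimes n}$, with
$$\langle f_1\otimes\cdots\otimes f_n,g_1\otimes\cdots\otimes g_n\rangle=\sum_{\pi\in\mathfrak S_n}q^{\mathrm{inv}(\pi)}\prod_{i}\langle f_i,g_{\pi(i)}\rangle .$$
Let $P_{\leq n}$ be the projection onto the tensors of length at most $n$, and let $Q$ be the operator equal to $q^n$ on $H^{\otimes n}$, where $0^0=1$. The left and right creation operators satisfy
\begin{equation}\label{rel}
\begin{aligned}
\ell(f)^*\ell(g)&=\langle f,g\rangle+q\,\ell(g)\ell(f)^*,& \ell(f)r(g)&=r(g)\ell(f),\\
r(f)^*r(g)&=\langle f,g\rangle+q\,r(g)r(f)^*,\quad& \ell(f)^*r(g)&=r(g)\ell(f)^*+\langle f,g\rangle Q.
\end{aligned}
\end{equation}
By \cite[Proposition 1]{Sn03}, the concatenation map $H\otimes\cF_q(H)\to\cF_q(H)\ominus\C\Omega$ and its inverse are bounded by constants $C_1$ and $C_2$ depending only on $q$. So for an orthonormal basis $(f_m)_m$ of $H$,
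\begin{equation}\label{sniady}
C_2^{-2}(1-P_{\leq0})\leq\sum_m\ell(f_m)\ell(f_m)^*\leq C_1^2 .
\end{equation}
Moreover, if $(h_i)_i$ is the image of an orthonormal sequence under an operator $B$, then
\begin{equation}\label{row}
\sum_i\ell(h_i)\ell(h_i)^*\leq C_1^2\|B\|^2\quad\text{and}\quad\sum_ir(h_i)r(h_i)^*\leq C_1^2\|B\|^2.
\end{equation}

Now let $H$ be the complexification of $H_\R$, with conjugation $I$. Write $U_t=A^{\ri t}$, so that $IAI=A^{-1}$. For $f\in\operatorname{dom}(A^{-1/2})$, put $W(f):=\ell(f)+\ell(IA^{-1/2}f)^*$. The real subspace $H_\sa:=\{f\mid IA^{-1/2}f=f\}$ has $\operatorname{dom}(A^{-1/2})$ as its complex span. We denote by $\fA_0$ the unital algebra generated by $W(H_\sa)$, by $\fA$ its norm closure, and we put $M=\Gamma_q(H_\R,U_t)\dpr:=\fA\dpr$.

We use the following facts from \cite{Hi02}. The vector $\Omega$ is cyclic and separating, and we write $\varphi$ for its vector state. Thus $\rL^2(M)=\cF_q(H)$, with right action $\zeta b=Jb^*J\zeta$. On $H^{\otimes n}$ the modular operator $\Delta$ is $(A^{-1})^{\otimes n}$, while $J$ applies $I$ to each letter and reverses their order. In particular $J\ell(f)J=r(If)$. The algebra $\fA_0$ is spanned by the Wick words. A Wick word of length $n$ is a linear combination of products of $m$ left creation operators followed by $n-m$ left annihilation operators, where $0\leq m\leq n$. There is a normal $\varphi$-preserving u.c.p.\ map $\Phi\colon M\to M$ with $\Phi(a)\Omega=Qa\Omega$. It multiplies Wick words of length $n$ by $q^n$, and $\Phi^n(a)\to\varphi(a)1$ strongly for every $a\in M$.

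We write $\Theta(a):=\Delta^{1/4}a\Omega$. In the notation of Haagerup's $\rL^p$-spaces, $\Omega=\varphi^{1/2}$ and $\Theta(a)=\varphi^{1/4}a\varphi^{1/4}$. For $a,b,x\in M$ with $x=x^*$, cyclicity of $\tr$ gives
\begin{equation}\label{crossing}
\langle\Omega,a\Omega b\rangle=\langle\Theta(b^*),\Theta(a)\rangle,\qquad
\langle\Theta(x),a\Theta(x)b\rangle=\langle\Theta(b^*),x\Theta(a)x\rangle .
\end{equation}

\subsection*{Bimodules}

All bimodules over von Neumann algebras are normal Hilbert bimodules. The \emph{coefficient} of a vector $\zeta$ is the form $(a,b)\mapsto\langle\zeta,a\zeta b\rangle$. It determines the sub-bimodule generated by $\zeta$. In an irreducible bimodule, two unit vectors with the same coefficient are proportional.

We refer to \cite[Section IX.3]{Ta03} for the relative tensor product. If $T\colon\rL^2(M)\to\cH$ is a bounded right module map and $\cK$ is a bimodule, we have the map $T\otimes1\colon\cK\to\cH\otimes_M\cK$. For $a\in M$, the operator $(T\otimes1)^*a(T\otimes1)$ is the left action of $T^*aT\in M$ on $\cK$. For a bounded left module map $T'\colon\cK\to\rL^2(M)$, we have
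\begin{equation}\label{interchange}
(1\otimes T')(T\otimes1)=TT'.
\end{equation}

A bimodule is \emph{min-continuous} if its representation of $M\odot M^\op$ is bounded for the minimal tensor norm. We need the following consequence of the fact that exact C$^*$-algebras have property C; see \cite[Lemma 9.2.9 and Section 9.3]{BO08}. Its use in this context goes back to \cite{Oz04}.

\begin{lem}\label{exact}
Let $\fA$ be a $\sigma$-weakly dense exact $\mathrm C^*$-subalgebra of a von Neumann algebra $M$. An $M$-$M$-bimodule is min-continuous as soon as its representation of $\fA\odot\fA^\op$ is bounded for the minimal tensor norm.
\end{lem}

\section{Fock modules}

In this section $q\in(-1,1)$ and $(H_\R,U_t)$ are arbitrary. We decompose the bimodules which carry left and right creation operators. The method is the usual Wick ordering argument; see \cite{JSW95}, and see \cite{LS23,DY26} for related two-sided versions.

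\begin{df}
A \emph{Fock module} over $H$ is a graded Hilbert space $\cG=\bigoplus_{n\geq0}\cG_n$ with bounded operators $\ell(f),r(f)$ of degree one, depending linearly on $f\in H$ and satisfying \eqref{rel}, where $Q=q^n$ on $\cG_n$.
\end{df}

For instance, $\cF_q(H')$ is a Fock module over $H$ whenever $H\subset H'$. So is the graded ultraproduct $\bigoplus_n(H^{\otimes n})_\omega$.

For $\alpha=f_1\otimes\cdots\otimes f_m$, put $\ell(\alpha):=\ell(f_1)\cdots\ell(f_m)$ and $r(\alpha):=r(f_m)\cdots r(f_1)$, and extend these linearly. Let $\cG$ be a Fock module, let $E\subset H$ be a subspace, and let $w\in\cG$ be killed by $\ell(f)^*$ for all $f\in E$. Moving annihilation operators to the right, we obtain
\begin{equation}\label{wick}
aw=\ell(a\Omega)w\quad\text{for every $\ast$-polynomial $a$ in $\ell(E)$}.
\end{equation}
The same holds with $r$ in place of $\ell$. If in addition $w\in\cG_n$, the last relation in \eqref{rel} gives, for every algebraic tensor $\beta$,
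\begin{equation}\label{cross}
\ell(f)^*r(\beta)w=q^n\,r(\ell(f)^*\beta)w\quad(f\in E).
\end{equation}

Put $\cG^\circ:=\bigcap_{f\in H}\ker\ell(f)^*$. By \eqref{wick}, the map $\alpha\otimes w\mapsto\ell(\alpha)w$ is an isometry from $\cF_q(H)\otimes\cG^\circ$ into $\cG$. It is onto by induction on the degree, because $\cG_n\ominus(\cG^\circ\cap\cG_n)$ is the closed span of $\ell(H)\cG_{n-1}$. Hence
\begin{equation}\label{left}
\cG=\cF_q(H)\otimes\cG^\circ,\quad\text{with $\ell(f)$ acting as $\ell(f)\otimes1$},
\end{equation}
and there is a similar decomposition on the right. In particular \eqref{row} holds in $\cG$.

It follows that $M$ acts normally on $\cG$ from both sides. For $f\in H_\sa$, the element $W(f)$ acts by $\ell(f)+\ell(f)^*$ on the left and by $r(If)+r(If)^*$ on the right. By \eqref{rel}, the commutator of a left and a right generator is $cQ$, with a scalar $c$ that does not depend on $\cG$. Since $c=0$ on $\cF_q(H)$, \emph{every Fock module is an $M$-$M$-bimodule}.

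We also note that $\fA$ is exact. Indeed, for a finite dimensional $E\subset H$, the C$^*$-algebra generated by $\ell(E)$ on $\cF_q(E)$ is exact \cite{KN11}. By \eqref{left} applied over $E$, it is isomorphic to the one generated by $\ell(E)$ on $\cF_q(H)$. Exactness passes to inductive limits and to subalgebras.

\begin{lem}\label{lowest}
Let $\cG$ be a Fock module and $D\subset H_\sa$ a real subspace. Let $\fA_D$ be the unital algebra generated by $W(D)$, and consider the graded subspace
$$\cG^D:=\{w\in\cG\mid\ell(f)^*w=r(If)^*w=0\text{ for all }f\in D\}.$$
\begin{enumerate}
\item[$\rm(1)$] The span of $\fA_D\,\cG^D\,\fA_D$ is dense in $\cG$.
\item[$\rm(2)$] For $w\in\cG^D\cap\cG_n$, $w'\in\cG^D$ and $a,b\in\fA_D$, we have
$$\langle w',awb\rangle=\langle w',w\rangle\,\langle a^*\Omega,Q^n(\Omega b)\rangle .$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that the closed span contains $\cG_m$ for all $m<n$. For $\zeta\in\cG_{n-1}$ and $f\in D$, it contains $\ell(f)\zeta=W(f)\zeta-\ell(f)^*\zeta$, and similarly $r(If)\zeta$. The orthogonal complement of these vectors in $\cG_n$ is $\cG^D\cap\cG_n$. So it contains $\cG_n$.

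(2) Put $\alpha:=a^*\Omega$ and $\beta:=\Omega b$. By \eqref{wick}, $a^*w'=\ell(\alpha)w'$ and $wb=r(\beta)w$. If $\alpha_m$ is the part of $\alpha$ of length $m$, then \eqref{cross} gives
$$\langle\ell(\alpha_m)w',r(\beta)w\rangle=q^{nm}\langle w',r(\ell(\alpha_m)^*\beta)w\rangle=q^{nm}\langle\alpha_m,\beta\rangle\langle w',w\rangle .$$
The last equality holds because the letters of $\beta$ lie in the span of $ID$ and $w'\in\cG^D$. Now sum over $m$.
\end{proof}

Let $(s_i)_{i\geq1}$ be an orthonormal basis of $\ell^2$. In $\cF_q(H\oplus\ell^2)$, put $\eta_0:=\Omega$ and $\eta_k:=s_k\otimes\cdots\otimes s_1$. Define
$$\cE_k:=\overline{\operatorname{span}}\{\alpha\otimes\eta_k\otimes\beta\mid\alpha,\beta\text{ words in }H\},$$
where empty words are allowed. This is a Fock module. Its lowest degree is $k$, and its part of degree $k$ is $\C\eta_k$. All other spanning words begin or end with a letter of $H$, so $\cE_k^{H_\sa}=\C\eta_k$. By Lemma \ref{lowest} and \eqref{crossing}, the unit vector $\eta_k$ is cyclic, with coefficient
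\begin{equation}\label{coeff}
\langle\eta_k,a\eta_kb\rangle=\langle\Omega,\Phi^k(a)\Omega b\rangle=\langle\Theta(b^*),Q^k\Theta(a)\rangle\quad(a,b\in M).
\end{equation}
Since $Q$ commutes with $J$ and $\Delta$, this form is symmetric in $(a,b)$ and invariant under the modular action. We have $\cE_0=\rL^2(M)$. If $q=0$ and $k\geq1$, then $\cE_k$ is the coarse bimodule.

Define isometries $L_{\eta_k},R_{\eta_k}\colon\rL^2(M)\to\cE_k$ by $L_{\eta_k}(\Omega b)=\eta_kb$ and $R_{\eta_k}(a\Omega)=a\eta_k$. The first is a right module map and the second is a left module map. By \eqref{coeff}, for $a,b\in M$ and $\zeta\in\rL^2(M)$,
\begin{equation}\label{LR}
L_{\eta_k}^*aL_{\eta_k}=\Phi^k(a),\qquad R_{\eta_k}^*\big((R_{\eta_k}\zeta)b\big)=\zeta\,\Phi^k(b).
\end{equation}

\begin{prop}\label{fusion}
The following statements hold.
\begin{enumerate}
\item[$\rm(1)$] As a bimodule, every Fock module $\cG$ is a direct sum of copies of the $\cE_k$, with at most $\dim\cG_k$ copies of $\cE_k$.
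\item[$\rm(2)$] The vector $(L_{\eta_j}\otimes1)\eta_k\in\cE_j\otimes_M\cE_k$ generates a copy of $\cE_{j+k}$. Its orthogonal complement is a direct sum of copies of $\cE_i$ with $i>j+k$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Apply Lemma \ref{lowest} to a homogeneous orthonormal basis of $\cG^{H_\sa}$.

(2) Let $H\subset H'\subset H\oplus\ell^2$ and let $s$ be a unit vector orthogonal to $H'$. On $\cF_q(H')$ we have $\ell(s)^*\ell(s)=1$. Also $\ell(s)^*\ell(f)=q\,\ell(f)\ell(s)^*$ for $f\in H$. Hence $\ell(s)^*a\ell(s)=\Phi(a)$ on $\cF_q(H')$ for every Wick word $a$, and by normality for every $a\in M$. Put $S:=\ell(s_{j+k})\cdots\ell(s_{k+1})$. Then
$$\langle S\zeta',aS\zeta\rangle=\langle\zeta',\Phi^j(a)\zeta\rangle\quad(\zeta,\zeta'\in\cE_k,\ a\in M),$$
and $S$ commutes with the right action. So the formula
\begin{equation}\label{model}
a(L_{\eta_j}\otimes1)\zeta\mapsto aS\zeta
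\end{equation}
defines an isometric bimodule map from $\cE_j\otimes_M\cE_k$ into the Fock module
$$\cE_{j,k}:=\overline{\operatorname{span}}\{\alpha\otimes s_{j+k}\otimes\cdots\otimes s_{k+1}\otimes\gamma\otimes\eta_k\otimes\beta\mid\alpha,\gamma,\beta\text{ words in }H\}.$$
Each spanning word either lies in $S\cE_k$ or is obtained by applying some $\ell(f)$ to a shorter one. By the induction used in Lemma \ref{lowest}(1), the map is onto. The lowest degree of $\cE_{j,k}$ is $j+k$, and its part of that degree is spanned by $S\eta_k=\eta_{j+k}$. We conclude by (1).
\end{proof}

The next result is the case of the trivial group in \cite[Theorem A]{Is26}. Our proof combines a trace class estimate in the style of \cite{Av11} with the deformation argument of \cite{DP23}.

\begin{prop}\label{AO}
Let $z\in\fA_0\odot\fA_0^\op$ act on $\cF_q(H)$. Then
$$\lim_{n\to\infty}\|z(1-P_{\leq n})\|\leq\|z\|_{\min}.$$
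\end{prop}

\begin{proof}
Choose a finite dimensional $D\subset H_\sa$ with $z\in\fA_D\odot\fA_D^\op$. Let $E$ be the complex span of $ID$, and fix $k\geq1$ with $|q|^k\dim E<1$.

We first show that $z$ has norm at most $\|z\|_{\min}$ on any Fock module $\cG$ whose degrees are all at least $k$. Let $w\in\cG^D$ be a unit vector of degree $n\geq k$. For $a,b\in\fA_D$ we have $\Omega b\in\cF_q(E)$, so Lemma \ref{lowest}(2) gives
$$\langle w,awb\rangle=\sum_\beta q^{n|\beta|}\langle\Omega,a\beta\rangle\langle\beta,\Omega b\rangle .$$
Here $\beta$ runs over a homogeneous orthonormal basis of $\cF_q(E)$, and $|\beta|$ is its length. Since $\sum_\beta|q|^{n|\beta|}<\infty$, this positive functional on $\fA_D\odot\fA_D^\op$ is bounded for the minimal norm. So the cyclic representation generated by $w$ is contractive for that norm. These representations generate $\cG$ by Lemma \ref{lowest}(1), which proves the assertion.

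For $0<\varepsilon<1$, let $F_\varepsilon\colon\cF_q(H)\to\cF_q(H\oplus H)$ be the second quantization of the isometry $f\mapsto f_\varepsilon:=(\sqrt{1-\varepsilon}f,\sqrt\varepsilon f)$. We regard $\cF_q(H\oplus H)$ as a Fock module over $H\oplus0$. We have $F_\varepsilon\ell(f)=\ell(f_\varepsilon)F_\varepsilon$ and $F_\varepsilon\ell(f)^*=\ell(f_\varepsilon)^*F_\varepsilon$, and likewise for $r$. Therefore $\|F_\varepsilon z-zF_\varepsilon\|\to0$ as $\varepsilon\to0$.

Let $\Pi$ be the projection onto the closed span of the words with fewer than $k$ letters from $0\oplus H$. The range of $1-\Pi$ is a Fock module with degrees at least $k$. If $G$ is the second quantization of $1\oplus\frac12$, then $\Pi\leq2^kG$, and $F_\varepsilon^*GF_\varepsilon=(1-\varepsilon/2)^n$ on $H^{\otimes n}$. Thus $\|\Pi F_\varepsilon(1-P_{\leq n})\|\to0$ as $n\to\infty$. Since $F_\varepsilon$ is an isometry, we obtain
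$$\lim_{n\to\infty}\|z(1-P_{\leq n})\|\leq\|z\|_{\min}+\|F_\varepsilon z-zF_\varepsilon\|.$$
Let $\varepsilon\to0$.
\end{proof}

\section{Two key lemmas}

We keep the notation of the previous section.

\subsection*{A lemma for quadratic elements}

If $A$ has no bounded spectral subspace of infinite dimension, the averaging of field operators from \cite{DY26} is not available. We average $q$-commutators instead. The large terms cancel in them, so they remain bounded after normalization.

\begin{lem}\label{key1}
Assume that $\dim H_\R=\infty$. There is a bounded sequence of selfadjoint elements $x_i\in M$ such that, with $t_d:=\frac1d\sum_{i=1}^dx_i\otimes x_i^\op\in M\odot M^\op$:
\begin{itemize}
\item[$\rm(i)$] on every Fock module, $t_d\to Q^2$ in norm and $x_i\otimes x_i^\op\to Q^2$ weakly;
\item[$\rm(ii)$] $\|t_d\|_{\min}\to0$;
\item[$\rm(iii)$] $\|x_i\Omega-\Omega x_i\|\to0$.
\end{itemize}
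\end{lem}

\begin{proof}
We first choose an orthonormal sequence $(g_i)_i$ in $H$ and numbers $\lambda_i\geq1$. If $\ker(A-1)$ is infinite dimensional, take $g_i\in\ker(A-1)$ with $g_i\perp Ig_i$, and put $\lambda_i:=1$.

Otherwise the spectral subspace of $A$ for $(1,\infty)$ is infinite dimensional. In this case we take $g_i$ with spectral support in a set of the form
$$[\mu_i,(1+1/i)\mu_i]\cap(\lambda_i,2\lambda_i],\qquad\lambda_i\in\{1,2,4,\ldots\}.$$
To find $g_i$, partition $(1,\infty)$ into intervals contained in such sets, with only finitely many of them meeting any bounded set. Either one of these intervals has an infinite dimensional spectral subspace, or infinitely many have a nonzero one. In both cases we can pick $g_i$ orthogonal to $g_1,\ldots,g_{i-1}$.

Define $h(t):=1$ on $(0,1]$, and $h(t):=(2^{-m}t)^{1/4}$ on $(2^m,2^{m+1}]$ for $m\geq0$. Then $1\leq h\leq2$. Put
$$a_i:=h(A)g_i,\qquad b_i:=Ih(A)^{-1}g_i.$$
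Each of the sequences $(a_i)$, $(b_i)$, $(Ia_i)$, $(Ib_i)$ is the image of an orthonormal sequence under an operator of norm at most $2$. Moreover,
\begin{equation}\label{pairings}
IA^{-1/2}a_i=\lambda_i^{-1/2}b_i,\qquad\langle a_i,Ib_i\rangle=\langle b_i,Ia_i\rangle=1,\qquad\langle a_i,Ia_i\rangle=\langle b_i,Ib_i\rangle=0 .
\end{equation}
Put $c_i:=W(a_i)=\ell(a_i)+\lambda_i^{-1/2}\ell(b_i)^*$ and $Z_i:=\ell(b_i)\ell(a_i)-q\,\ell(a_i)\ell(b_i)$. By the first relation in \eqref{rel},
\begin{align*}
y_i&:=\lambda_i^{1/2}\big(c_i^*c_i-q\,c_ic_i^*-\|a_i\|^2+q\lambda_i^{-1}\|b_i\|^2\big)\\
&\phantom{:}=Z_i+Z_i^*+(1-q^2)\lambda_i^{-1/2}\ell(b_i)\ell(b_i)^* .
\end{align*}
The first line shows that $y_i\in M$, and the second that $\sup_i\|y_i\|<\infty$. We put $x_i:=(1-q^2)^{-1/2}y_i$.

The vector $y_i\Omega=b_i\otimes a_i-q\,a_i\otimes b_i$ lies in the spectral subspace of $\Delta$ for the interval $[(1+1/i)^{-1},1+1/i]$. Since $\Omega x_i=\Delta^{1/2}x_i\Omega$, we get (iii).

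On a Fock module, the right action of $y_i$ is given by the same expression, with $r(Ia_i)$ and $r(Ib_i)$ in place of $\ell(a_i)$ and $\ell(b_i)$. Let $Z_i'$ be the operator corresponding to $Z_i$. Call a monomial \emph{small} if it begins with a creation operator or ends with an annihilation operator, of one of the vectors $a_i,b_i,Ia_i,Ib_i$. In the expansion of the product of the left and right actions of $y_i$, every monomial is small except for those in $Z_i^*Z_i'$. By \eqref{rel},
$$\ell(f_1)^*\ell(f_2)^*r(f_3)r(f_4)=\big(\langle f_2,f_4\rangle\langle f_1,f_3\rangle+q\langle f_2,f_3\rangle\langle f_1,f_4\rangle\big)Q^2+\cdots,$$
where each omitted term begins with $r(f_3)$ or $r(f_4)$, or ends with $\ell(f_2)^*$. So up to small monomials, $Z_i^*Z_i'$ is $Q^2$ times the scalar
$$\langle b_i\otimes a_i-q\,a_i\otimes b_i,\ Ia_i\otimes Ib_i-q\,Ib_i\otimes Ia_i\rangle=1-q^2-q^2+q^2=1-q^2,$$
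where we used \eqref{pairings}.

It follows that $x_i\otimes x_i^\op-Q^2$ is a sum of a fixed number of terms of the form $T_iY_i$ or $Y_iT_i^*$. Here $\sup_i\|Y_i\|<\infty$, and $(T_i)_i$ is one of the sequences $\ell(a_i)$, $\ell(b_i)$, $r(Ia_i)$, $r(Ib_i)$. By \eqref{row} we have $\sum_iT_iT_i^*\leq4C_1^2$. Hence $T_i^*\to0$ strongly, and
$$\Big\|\sum_{i=1}^dT_iY_i\Big\|\leq\Big\|\sum_{i=1}^dT_iT_i^*\Big\|^{1/2}\Big\|\sum_{i=1}^dY_i^*Y_i\Big\|^{1/2}\leq2C_1\sqrt d\,\sup_i\|Y_i\| .$$
The terms $Y_iT_i^*$ are handled by taking adjoints. This proves (i).

The operators $\ell(f)\otimes1$ and $1\otimes r(f)$ on $\cF_q(H)\otimes\cF_q(H)$ satisfy \eqref{row}, and they satisfy \eqref{rel} with $Q$ replaced by $0$. So the same computation proves (ii).
\end{proof}

\begin{prop}\label{irreducible}
Assume that $q\neq0$ and $\dim H_\R=\infty$.
\begin{enumerate}
\item[$\rm(1)$] The bimodules $\cE_k$, $k\geq0$, are irreducible and pairwise non-isomorphic, and none of them is min-continuous. In particular $M$ is a factor.
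\item[$\rm(2)$] The vectors $v_i:=\Theta(x_i)\in\rL^2(M)$ satisfy $\lim_i\langle v_i,av_ib\rangle=\langle\eta_2,a\eta_2b\rangle$ for all $a,b\in M$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) A bimodule endomorphism of $\cE_k$ commutes with $Q^2=\lim_dt_d$. So it preserves the eigenspace $\C\eta_k$, and it is a scalar because $\eta_k$ is cyclic. The norm of $t_d$ on $\cE_k$ tends to $q^{2k}$. This number determines $k$ and is nonzero, whereas $\|t_d\|_{\min}\to0$.

(2) By \eqref{crossing} and Lemma \ref{key1}(i), the limit is $\langle\Theta(b^*),Q^2\Theta(a)\rangle$. Now use \eqref{coeff}.
\end{proof}

\subsection*{A lemma for tensor products}

By \eqref{left}, we have identifications of left modules
$$\cE_k=\rL^2(M)\otimes\cE_k^\circ,\qquad\cE_j\otimes_M\cE_k=\cE_j\otimes\cE_k^\circ .$$
The second key lemma locates the lowest summand of the tensor product in these coordinates. It is essential that the estimate does not depend on $j$.

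\begin{lem}\label{key2}
Put $C:=C_1C_2$ and assume that $C|q|^k\leq1/2$. For every $j\geq0$ and every $\zeta$ in the sub-bimodule of $\cE_j\otimes\cE_k^\circ$ generated by $(L_{\eta_j}\otimes1)\eta_k$, we have
$$\|\zeta-(R_{\eta_j}R_{\eta_j}^*\otimes1)\zeta\|\leq4C|q|^k\|\zeta\| .$$
\end{lem}

\begin{proof}
For $i\geq0$, let $\cV_i:=\eta_i\otimes\cF_q(H)\subset\cE_i$, and let $\pi_i$ be the projection of $\cE_i$ onto $\cE_i^\circ$. The words $\alpha\otimes\eta_i\otimes\beta$ with $\alpha$ nonempty are killed by $\pi_i$, so $\pi_i\cV_i$ is dense in $\cE_i^\circ$. For $v=\eta_i\otimes\beta\in\cV_i$ and $f\in H$, we have $\|v\|=\|\beta\|$ and $\ell(f)^*v=q^i\,\eta_i\otimes\ell(f)^*\beta$. By \eqref{sniady} and \eqref{left},
$$\|v-\pi_iv\|^2\leq C_2^2\sum_m\|\ell(f_m)^*v\|^2=C_2^2q^{2i}\sum_m\|\ell(f_m)^*\beta\|^2\leq C^2q^{2i}\|v\|^2 .$$

We now identify $\cE_j\otimes_M\cE_k$ with $\cE_{j,k}$ by \eqref{model}. The sub-bimodule in the statement becomes $\cE_{j+k}$, and the range of $R_{\eta_j}R_{\eta_j}^*\otimes1$ becomes the left module generated by $S\cE_k^\circ$. Since $\ell(f)^*S=q^jS\ell(f)^*$ for $f\in H$, both $\cE_{j+k}^\circ$ and $S\cE_k^\circ$ are closed subspaces of $\cE_{j,k}^\circ$. In the decomposition \eqref{left} of $\cE_{j,k}$, the two left modules that we compare are
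$$\cF_q(H)\otimes\cE_{j+k}^\circ\quad\text{and}\quad\cF_q(H)\otimes S\cE_k^\circ .$$
So it suffices to show that $\operatorname{dist}(w,S\cE_k^\circ)\leq4C|q|^k\|w\|$ for all $w\in\cE_{j+k}^\circ$.

By density we may assume that $w=\pi_{j+k}v$ with $v\in\cV_{j+k}$. Then $\|v\|\leq2\|w\|$. Write $v=Sv'$ with $v'\in\cV_k$. As $S$ is isometric on $\cE_k$,
$$\|w-S\pi_kv'\|\leq\|w-v\|+\|v'-\pi_kv'\|\leq2C|q|^k\|v\|\leq4C|q|^k\|w\| .\qedhere$$
\end{proof}

\section{Proofs of Main Theorem and Corollary}

\begin{proof}[Proof of Main Theorem]
We identify $M$ with $eNe$ by means of $\theta$, so that $\rL^2(M)=e\rL^2(N)e$. We extend the vacuum state $\varphi$ of $M$ to a normal state on $N$ with support $e$, and we denote the vacuum state of $N$ by $\psi$. The two vacuum vectors are $\Omega=\varphi^{1/2}$ and $\Omega'=\psi^{1/2}$. The other objects attached to the two Fock spaces are marked with $M$ or $N$.

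\begin{claim}\label{claim1}
We have $p\neq0$ and $\dim K_\R=\infty$, and $\cE_2^M\simeq e\cE_k^Ne$ for some $k\geq1$.
\end{claim}

\begin{proof}[Proof of Claim]
Take $v_i\in\rL^2(M)$ as in Proposition \ref{irreducible}(2), and put $v:=(v_i)_\omega$ in the Hilbert space ultraproduct $\rL^2(N)_\omega$. Then $v=eve$ and
$$\langle v,avb\rangle=\langle\eta_2^M,(eae)\eta_2^M(ebe)\rangle\quad(a,b\in N).$$
This form is separately normal. So $\cH:=\overline{\operatorname{span}}\,NvN$ is a normal $N$-$N$-bimodule, and $e\cH e\simeq\cE_2^M$. By normality, $\fA^Nv\,\fA^N$ already has dense span in $\cH$.

Let $P$ be the projection of $\rL^2(N)_\omega$ onto the Fock module $\cG:=\bigoplus_n(K^{\otimes n})_\omega$. It commutes with both actions of $\fA^N$. Suppose that $Pv=0$. Then $\cH\perp\cG$, so every $(\zeta_i)_\omega\in\cH$ satisfies $\lim_{i\to\omega}\|P^N_{\leq n}\zeta_i\|=0$ for all $n$. By Proposition \ref{AO} and Lemma \ref{exact}, $\cH$ is min-continuous. Then so is $\cE_2^M$, contrary to Proposition \ref{irreducible}(1). Hence $Pv\neq0$.

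Give $\cG$ the normal bimodule structure that it has as a Fock module. The map $P\colon\cH\to\cG$ is $\fA^N$-bimodular, and therefore $N$-bimodular. By Proposition \ref{fusion}(1), there is an $N$-bimodule map from $\cH$ to some summand $\cE_k^N$ of $\cG$ which does not kill $v$. Since $\cE_2^M$ is irreducible, it embeds into $e\cE_k^Ne$.

We cannot have $k=0$, because $e\cE_0^Ne=\cE_0^M$. If $K$ were finite dimensional, then $\cG=\cE_0^N$, so $K$ is infinite dimensional. If $p$ were $0$, then $\cE_k^N$ would be coarse and $\cE_2^M$ min-continuous, so $p\neq0$. Now Proposition \ref{irreducible} applies to $N$. Thus $e\cE_k^Ne$ is irreducible and the embedding is onto.
\end{proof}

As $N$ is a factor, $\cH\mapsto e\cH e$ is an equivalence from $N$-$N$-bimodules to $M$-$M$-bimodules which respects tensor products. Put $X_j:=\cE_j^M$ and $Y_i:=e\cE_i^Ne$. Each of these two families consists of pairwise non-isomorphic irreducible bimodules. By Proposition \ref{fusion}(2) and induction,
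\begin{equation}\label{fusionrule}
X_{j_1}\otimes_M\cdots\otimes_MX_{j_n}\simeq X_{j_1+\cdots+j_n}\oplus(\text{copies of $X_j$ with }j>j_1+\cdots+j_n),
\end{equation}
and the same rule holds for the $Y_i$.

\begin{claim}\label{claim2}
We have $X_{2n}\simeq Y_{kn}$ for every $n\geq1$.
\end{claim}

\begin{proof}[Proof of Claim]
Let $\Sigma$ be the set of pairs $(j,i)$ of positive integers with $X_j\simeq Y_i$. Let $(j,i)\in\Sigma$ and $n\geq1$. Then $X_{nj}$ embeds into $Y_i^{\otimes n}$, so $(nj,i_n)\in\Sigma$ for some $i_n\geq ni$.

Take any other pair $(j',i')\in\Sigma$. Some residue class modulo $i'$ contains $i_n$ for infinitely many $n$; fix one such index $n_0$. For infinitely many $n$ we can write $i_n=i_{n_0}+mi'$ with $m\geq1$. Then
$$X_{nj}\simeq Y_{i_n}\subset Y_{i_{n_0}}\otimes_MY_{i'}^{\otimes m}\simeq X_{n_0j}\otimes_MX_{j'}^{\otimes m}.$$
By \eqref{fusionrule}, we get $nj\geq mj'\geq(ni-i_{n_0})j'/i'$. Letting $n\to\infty$ gives $j/i\geq j'/i'$.

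The two pairs were arbitrary, so $j/i$ is constant on $\Sigma$. In particular $i_n=ni$. Apply this to $(j,i)=(2,k)$.
\end{proof}

Put $\cE:=\cE_k^N$, $\eta:=\eta_k^N$, $\Lambda:=\Phi_M^2$ and $\Lambda':=\Phi_N^k$. By Claim \ref{claim1}, there is a unit vector $\xi\in e\cE e$ with
$$\langle\xi,a\xi b\rangle=\langle\Omega,\Lambda(a)\Omega b\rangle\quad(a,b\in M).$$
Let $L_\xi\colon\rL^2(N)\to\cE$ be the partial isometry with initial space $e\rL^2(N)$ such that $L_\xi(\Omega b)=\xi b$ for $b\in N$. It is a right module map, and $L_\xi^*aL_\xi=\Lambda(eae)$ for $a\in N$. We will study the contraction
$$\Psi:=R_\eta^*L_\xi\colon\rL^2(N)\to\rL^2(N),$$
which satisfies $\Psi=e\Psi e$.

\begin{claim}\label{claim3}
The powers $\Psi^m$ do not converge strongly to $0$.
\end{claim}

\begin{proof}[Proof of Claim]
Define unit vectors in $\cE^{\otimes n}=\cE\otimes_N\cdots\otimes_N\cE$ by $\xi^{(1)}:=\xi$, $\eta^{(1)}:=\eta$ and
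$$\xi^{(n+1)}:=(L_\xi\otimes1)\xi^{(n)},\qquad\eta^{(n+1)}:=(L_\eta\otimes1)\eta^{(n)} .$$
Their coefficients are given by $\Lambda^n$ and $(\Lambda')^n$. So $\eta^{(n)}$ generates a copy of $\cE_{kn}^N$, and $\xi^{(n)}\in e\cE^{\otimes n}e$ generates a copy of $X_{2n}$ over $M$. By \eqref{fusionrule}, $\cE^{\otimes n}$ contains only one copy of $\cE_{kn}^N$. Hence Claim \ref{claim2} gives
\begin{equation}\label{inside}
\xi^{(n)}\in\overline{\operatorname{span}}\,N\eta^{(n)}N\quad\text{for all }n\geq1 .
\end{equation}
We identify the right hand side with $\cE_{kn}^N$, so that $\eta^{(n)}=\eta_{kn}^N$.

Define $L_{\xi^{(m)}}$ in the same way as $L_\xi$. We have
$$L_{\xi^{(m+1)}}=(L_\xi\otimes1)L_{\xi^{(m)}},\qquad R_{\eta^{(m+1)}}=(1\otimes R_{\eta^{(m)}})R_\eta .$$
By \eqref{interchange} and induction, $R_{\eta^{(m)}}^*L_{\xi^{(m)}}=\Psi^m$.

Let $C$ be the constant of Lemma \ref{key2} for the parameter $p$, and fix $n$ with $4C|p|^{kn}\leq1/2$. Regard $\xi^{(n)}$ as a vector in $\rL^2(N)\otimes(\cE_{kn}^N)^\circ$. For every $m\geq1$, by \eqref{inside} for $m$ and $n$,
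$$\xi^{(m+n)}=(L_{\xi^{(m)}}\otimes1)\xi^{(n)}\in\cE_{km}^N\otimes_N\cE_{kn}^N=\cE_{km}^N\otimes(\cE_{kn}^N)^\circ .$$
By \eqref{inside} for $m+n$, this unit vector lies in the sub-bimodule generated by $\eta^{(m+n)}=(L_{\eta^{(m)}}\otimes1)\eta^{(n)}$. So Lemma \ref{key2} gives
$$\|(\Psi^m\otimes1)\xi^{(n)}\|=\|(R_{\eta^{(m)}}^*\otimes1)\xi^{(m+n)}\|\geq1/2\quad\text{for all }m\geq1 .$$
This would be impossible if the contractions $\Psi^m$ tended strongly to $0$.
\end{proof}

\begin{claim}\label{claim4}
After multiplying $\xi$ by a scalar of modulus one, $\Psi$ is selfadjoint.
\end{claim}

\begin{proof}[Proof of Claim]
The coefficient of $\eta$ is symmetric and $\sigma^\psi$-invariant. So the formulas
$$\mathcal J(a\eta b):=b^*\eta a^*,\qquad\Upsilon_t(a\eta b):=\sigma_t^\psi(a)\eta\,\sigma_t^\psi(b)$$
define an antiunitary involution $\mathcal J$ of $\cE$ and a strongly continuous unitary group $(\Upsilon_t)_t$ which commutes with it. The coefficient of $\xi$ is also symmetric, so $\mathcal J\xi\in e\cE e$ has the same coefficient as $\xi$. By irreducibility, $\mathcal J\xi$ is a multiple of $\xi$. We rescale $\xi$ so that $\mathcal J\xi=\xi$.

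Let $w_t=\varphi^{\ri t}\psi^{-\ri t}\in N$ be the Connes cocycle \cite[Section VIII.3]{Ta03}. It is $\ast$-strongly continuous, and
$$w_0=w_tw_t^*=e,\qquad w_t^*w_t=\sigma_t^\psi(e),\qquad\sigma_t^\varphi(a)=w_t\sigma_t^\psi(a)w_t^*\quad(a\in M).$$
Let $\delta$ be the square root of the relative modular operator $\Delta_{\varphi,\psi}$. It is a nonsingular positive operator on $e\rL^2(N)$, and for $c\in eN$,
$$\delta(c\Omega')=\Omega c,\qquad\delta^{2\ri t}(c\Omega')=w_t\sigma_t^\psi(c)\Omega',\qquad\delta^{2\ri t}(\Omega c)=\Omega w_t\sigma_t^\psi(c).$$

Put $\xi_t:=w_t\Upsilon_t(\xi)w_t^*\in e\cE e$. For $a,b\in M$ we have
$$\langle\xi_t,a\xi_tb\rangle=\langle\xi,\sigma_{-t}^\varphi(a)\xi\sigma_{-t}^\varphi(b)\rangle=\langle\xi,a\xi b\rangle .$$
So $\xi_t=\chi(t)\xi$ with $|\chi(t)|=1$. Since $\mathcal J\xi_t=\xi_t$, the function $\chi$ is real. It is continuous and $\chi(0)=1$, so $\chi=1$. This means that $w_t\Upsilon_t(\xi)=\xi w_t$. Consequently, on $e\rL^2(N)$,
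$$w_t\Upsilon_tL_\xi=L_\xi\delta^{2\ri t}\quad\text{and}\quad w_t\Upsilon_tR_\eta=R_\eta\delta^{2\ri t}.$$
As $w_t\Upsilon_t$ is a unitary on $e\cE$, the operator $\Psi$ commutes with all $\delta^{2\ri t}$. Hence $\Psi\delta\subset\delta\Psi$.

Let $c,d\in eN$. Using $\mathcal J$, we get $\langle d\eta,\xi c\rangle=\langle c^*\xi,\eta d^*\rangle=\langle\xi d,c\eta\rangle$. Therefore
$$\langle d\Omega',\Psi(\Omega c)\rangle=\langle\Psi(\Omega d),c\Omega'\rangle=\langle\delta\Psi(d\Omega'),c\Omega'\rangle=\langle\Psi(d\Omega'),\Omega c\rangle .$$
Both $eN\Omega'$ and $\Omega eN$ are dense in $e\rL^2(N)$, so $\Psi=\Psi^*$.
\end{proof}

By Claims \ref{claim3} and \ref{claim4} and the spectral theorem, there is a unit vector $\zeta\in e\rL^2(N)$ with $\Psi\zeta=\pm\zeta$. Since $L_\xi\zeta$ and $R_\eta\zeta$ are unit vectors with inner product $\pm1$, we obtain
$$L_\xi\zeta=\pm R_\eta\zeta .$$
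Compare the left actions on the two sides, and then the right actions, using \eqref{LR}. This gives
$$\langle\zeta,\Lambda(a)\zeta\rangle=\langle\zeta,a\zeta\rangle\quad(a\in M),\qquad\langle\zeta,\zeta b\rangle=\langle\zeta,\zeta\Lambda'(b)\rangle\quad(b\in N).$$
Iterating, we find $\langle\zeta,a\zeta\rangle=\varphi(a)$ and $\langle\zeta,\zeta b\rangle=\psi(b)$. So the polar decomposition of $\zeta$ reads $\zeta=u\Omega'=\Omega u$, where $u\in N$ satisfies $u^*u=1$ and $uu^*=e$. The equality $L_\xi\zeta=\pm R_\eta\zeta$ now says that $\xi=\pm u\eta u^*$. Since also $\Omega=u\Omega'u^*$, a comparison of coefficients gives
$$\Lambda(a)=u\Lambda'(u^*au)u^*\quad(a\in M).$$

Thus the isomorphism $\theta_0:=\Ad(u^*)\circ\theta\colon M\to N$ preserves the vacuum states and satisfies $\theta_0\circ\Phi_M^2=\Phi_N^k\circ\theta_0$. The unitary
$$\cF_q(H)\to\cF_p(K);\quad a\Omega\mapsto\theta_0(a)\Omega'$$
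intertwines $Q_M^2$ with $Q_N^k$. It also intertwines the modular operators and the modular conjugations. The eigenspaces of $Q_M^2$ and $Q_N^k$ for the eigenvalue of second largest modulus are $H$ and $K$. So our unitary restricts to a unitary $O\colon H\to K$ which intertwines the conjugations and the one-parameter groups. That is, $O$ comes from an equivalence $(H_\R,U_t)\to(K_\R,V_t)$.

For $f\in H_\sa$ we have $\theta_0(W(f))\Omega'=Of=W(Of)\Omega'$, and hence $\theta_0(W(f))=W(Of)$. If $\|f\|=1$, then
$$2+q=\varphi(W(f)^4)=\psi(W(Of)^4)=2+p .$$
So $p=q$ and $\theta_0=\Gamma(O)$.
\end{proof}

\begin{proof}[Proof of Corollary]
(1) This is the case $e=1$ of Main Theorem, together with the existence of $\Gamma(O)$.

(2) The homomorphism is onto by Main Theorem. Its injectivity is contained in \cite[Corollary G]{Is26}, and can also be seen as follows. Suppose that $\Gamma(O)=\Ad(u)$. Then $\Ad(u)$ preserves $\varphi$ and commutes with $\Phi$, so $u\eta_1u^*$ has the same coefficient as $\eta_1$. By irreducibility and \eqref{coeff},
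$$|\langle\Theta(u),Q\Theta(u)\rangle|=|\langle\eta_1,u\eta_1u^*\rangle|=1 .$$
Since $\|\Theta(u)\|\leq1$, this forces $\Theta(u)\in\C\Omega$. So $u$ is a scalar and $O=1$.

The factor $M$ is full (see the next section), so $\Out(M)$ is a Polish group \cite{Co74}. The canonical implementation of $\Gamma(O)$ is the second quantization of $O$, which depends continuously on $O$ in the strong topology. A continuous bijective homomorphism between Polish groups is a homeomorphism.

(3) If $M\simeq eMe$, Main Theorem provides an isometry $u\in M$ with $uu^*=e$. As $M$ is finite, $e=1$.
\end{proof}

\section{Remark on fullness and bicentralizers}

Recall that the bicentralizer $\mathrm B(M,\varphi)$ consists of those $a\in M$ such that $ay_i-y_ia\to0$ $\ast$-strongly for every bounded sequence $(y_i)_i$ in $M$ with $\|y_i\varphi-\varphi y_i\|\to0$. The following statement is known \cite{HI20,KW24,HM26}. We record it because it follows directly from Lemma \ref{key1}, for all $q$ and with no distinction between the almost periodic and the weakly mixing case.

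\begin{prop}
Let $q\in(-1,1)$ and assume that $\dim H_\R=\infty$. Then $M=\Gamma_q(H_\R,U_t)\dpr$ is a full factor and $\mathrm B(M,\varphi)=\C$.
\end{prop}

\begin{proof}
Let $(a_n)_n$ be a centralizing sequence of contractions. Then $x_ia_n-a_nx_i\to0$ strongly for each $i$, so $t_d(a_n\Omega)-a_nt_d\Omega\to0$ for each $d$. As $Q^2\Omega=\Omega$, we get
$$(1-q^2)\limsup_n\|a_n\Omega-\varphi(a_n)\Omega\|\leq\limsup_n\|(1-Q^2)a_n\Omega\|\leq2\|t_d-Q^2\| .$$
The right hand side tends to $0$ as $d\to\infty$. The same applies to $(a_n^*)_n$. So $a_n-\varphi(a_n)\to0$ $\ast$-strongly, and $M$ is a full factor.

By Lemma \ref{key1}(iii), $\|x_i\varphi-\varphi x_i\|\leq2\|x_i\Omega-\Omega x_i\|\to0$. If $a\in\mathrm B(M,\varphi)$, then $x_ia\Omega x_i-ax_i\Omega x_i\to0$. Taking weak limits by Lemma \ref{key1}(i), we obtain $Q^2a\Omega=a\Omega$. Hence $a$ is a scalar.
\end{proof}

\end{document}
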